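\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\title{Weyl's law to all orders for arbitrary Archimedean type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the heat trace on the cusp forms of $\GL(n)$, or of an inner form, has a complete asymptotic expansion. The number field, the level and the Archimedean type are arbitrary. Consequently the cuspidal spectral zeta function is meromorphic in the whole plane. Over $\Q$ we compute the first logarithmic term, which is the higher rank analogue of Selberg's $-\frac{2}{\pi}T\log T$, and the first term containing the highest power of the logarithm. For the main term of Weyl's law it is enough to remove or to bound the Eisenstein series. Here we evaluate their contribution, by induction on $n$.
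\end{abstract}
\maketitle

\subsection*{Mathematics Subject Classification} Primary 11F72, Secondary 22E55, 58J35.

\section{Introduction}

This article carries Weyl's law for the cusp forms of general linear groups from its main term to a full asymptotic series.

Let $F$ be a number field with adele ring $\A$, and let $G$ be $\GL(n)$ or one of its inner forms over $F$. Let $A_G\cong\R_{>0}$ be the positive scalars in $G(F_\infty)$, let $K_\infty$ be a maximal compact subgroup, and put $d=\dim G(F_\infty)/A_GK_\infty$. We normalize the metric and the Casimir operator $\Omega$ by the form $\tr_{F/\Q}\tr(XY)$, using the reduced trace for inner forms. Let $K_f\subset G(\A_f)$ be open and compact, and let $(\tau,V_\tau)$ be a finite dimensional representation of $K_\infty$. On
$$\big(L^2_{\rm cusp}(A_GG(F)\backslash G(\A)/K_f)\otimes V_\tau\big)^{K_\infty}$$
the operator $-\Omega$ has eigenvalues $\lambda_1\le\lambda_2\le\cdots$. We put
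$$\Theta(T)=\sum_j e^{-\lambda_j/T^2},\qquad \zeta_{\rm cusp}(s)=\sum_{\lambda_j>0}\lambda_j^{-s}.$$
By Karamata's theorem, Weyl's law is equivalent to $\Theta(T)\sim aT^d$ with the same constant $a$ as on a compact space of equal volume.

Weyl's law was proved by Selberg \cite{Se} for congruence subgroups of $\mathrm{SL}(2)$, by Miller \cite{Mi} for $\mathrm{SL}(3,\Z)$, and by M\"uller \cite{Mu1} for $\mathrm{SL}(n)$. Lindenstrauss and Venkatesh \cite{LV} treated spherical forms on split adjoint groups, using operators with purely cuspidal image. Maiti \cite{Ma}, whose paper is our starting point, adapted their method to arbitrary $\tau$; see also \cite{Mu2}. Estimates for the remainder were obtained in \cite{LM,FL,FM}.

In rank one Selberg knew more. For the modular surface, with the metric of curvature $-1$, he proved
$$\#\{j:\lambda_j\le T^2\}=\frac{T^2}{12}-\frac2\pi\,T\log T+O(T).$$
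Half of the second term comes from the Eisenstein series. The works on higher rank just cited annihilate or bound the continuous spectrum, so they do not see such terms. The closest result is that of Matz and M\"uller \cite{MM1,MM2}. For neat $K_f$ they expand the \emph{regularized} heat trace, which is the whole geometric side of the trace formula and thus includes the residual and continuous spectra. Our first theorem concerns the cusp forms alone.

\begin{thmA}
For all $F$, $G$, $K_f$ and $\tau$ as above there is an asymptotic expansion
$$\Theta(T)\sim\sum_{j\ge0}\sum_{l=0}^{n-1}a_{jl}\,T^{d-j}(\log T)^l,\qquad T\to\infty.$$
The function $\zeta_{\rm cusp}$ extends meromorphically to $\mathbb C$. Its poles lie at the points $(d-j)/2$ and have order at most $n$.
\end{thmA}

Theorem C in Section 3 gives the same expansion for the joint spectrum, with a general test function and with prescribed local types at all places.

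Now let $G=\GL(n)$ over $\Q$, so that $d=d_n=n(n+1)/2-1$. Let $X_n=\mathrm{SL}(n,\R)/\mathrm{SO}(n)$ and let $K(N)\subset\GL(n,\hat\Z)$ be the principal congruence subgroup. For $N\ge3$ the corresponding locally symmetric space consists of $\varphi(N)/2$ copies of $\Gamma(N)\backslash X_n$. Put
$$v_n=(4\pi)^{-d_n/2}\vol(\GL(n,\Z)\backslash X_n),\qquad v_1=1,\qquad b_n=v_{n-1}\sqrt{\frac{n}{4\pi(n-1)}}.$$

\begin{thmB}
Let $n\ge3$ and $K_f=K(N)$.

(i) There is a polynomial $Q$ such that
$$\Theta(T)=Q(T)-c\,b_n\,T^{d-n+1}\log T+O(T^{d-n+1}).$$
Here $c=n-\frac12$ if $N=1$ and $\tau$ is trivial, and $c=\frac n4\dim\tau\,|\GL(n,\Z/N)|\,N^{1-n}$ if $N\ge3$ and $\tau$ is arbitrary.

(ii) For $N\ge3$, the first term of the expansion that contains $(\log T)^{n-1}$ is
$$\frac{n^{n-3/2}}{2\cdot n!}\cdot\frac{\dim\tau\,|\GL(n,\Z/N)|}{N^{n(n-1)/2}}\Big(-\frac{T\log T}{\sqrt{4\pi}}\Big)^{n-1}.$$
Thus $\zeta_{\rm cusp}$ has a pole of order exactly $n$ at $s=(n-1)/2$.
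\end{thmB}

These are statements about smoothed counts. They do not improve the remainder for a sharp cutoff, where the known errors are larger than the terms in Theorem B. We also do not treat other groups. Already for $\mathrm{Sp}(4)$, separating the residual spectrum from the cuspidal one involves the vanishing of central $L$-values.

We use Arthur's trace formula with test functions that concentrate on $K_\infty$. As in Selberg's computation, the primes then drop out of the logarithmic derivatives of the $L$-functions. What remains of the non-cuspidal spectrum is a sum over cusp forms on smaller groups. An induction of this kind, also involving spanning trees, was used by Yu \cite{Yu} over function fields.

A general level and a general $\tau$ cause two difficulties. First, the local intertwining operators are matrices, induced from non-tempered representations, and they have poles in the parameters over which we must sum. We remove this dependence with Arthur's descent formula, in the spirit of his treatment of tempered weighted characters \cite{A6}. Second, the resulting weights are not functions of the infinitesimal character, so Arthur's multipliers cannot produce them. We construct them directly, by an asymptotic version of the trace Paley--Wiener theorem of \cite{CD}.

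Section 2 collects the results that we quote, and Section 3 contains the calculus of expansions. The test functions are constructed in Section 4. Sections 5 and 6 treat the two sides of the trace formula, and Section 7 proves the theorems.

\section{Preliminaries}

\subsection{Groups} Except in \S7.2 we have $G=\GL(n)$, and we write $d_n$ for $d$. Let $K=\prod K_v$ be the standard maximal compact subgroup. Let $G_\infty^1=K_\infty\exp\fp$ be the kernel of $|\det|$ in $G(F_\infty)$. We give each $K_v$ mass one and $G^1_\infty/K_\infty$ the Riemannian measure. Levi subgroups contain the diagonal torus $M_0$, and the notation $\fa_M^L$, $W^M$ is Arthur's. Let $\Pi_n$ be the set of cuspidal representations of $G(\A)$ trivial on $A_G$. Each occurs with multiplicity one.

\subsection{Local types} For each $v$ and $m$, fix representatives of the discrete series of $\GL(m,F_v)$ modulo twists by $|\det|^{it}$. We include the trivial character, and for $v\mid\infty$ we take them trivial on $\R_{>0}$. Every $\sigma\in\Pi_n$ has local components
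\begin{equation}\label{loc}
\sigma_v\cong\delta_1|\det|^{\nu_1}\times\cdots\times\delta_m|\det|^{\nu_m},\qquad|\re\nu_a|<\tfrac12,
\end{equation}
with the $\delta_a$ among these representatives \cite[\S3]{MS}. We call the multiset $\ft_v=\{\delta_a\}$ the \emph{type} of $\sigma_v$, and write $\Pi_n(\ft)$ for the set of $\sigma$ of type $\ft=(\ft_v)_v$.

We abbreviate $(\ft_v)_{v\mid\infty}$ to $\delta$. Its blocks are characters of $\{\pm1\}$ or $\mathrm U(1)$, and discrete series $D_\ell$ of $\GL(2,\R)$ with $\ell\ge2$. Let $\fa_\delta\subset\fp$ be the corresponding space of block scalar matrices. The Archimedean exponents in \eqref{loc} define $\nu_\sigma\in\fa_{\delta,\mathbb C}^*$, up to the group $W_\delta$ that permutes equal blocks at the same place. We need three facts.

\begin{itemize}
\item The restriction of $\sigma$ to $K$ depends only on $\ft$, and a given $K$-type occurs for only finitely many $\ft$.
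\item By Donnelly's bound \cite{Do}, the number of $\sigma\in\Pi_n(\ft)$ with $\|\nu_\sigma\|\le R$ is $O((1+R)^{d_n})$.
\item For finite $v$ and each $\ft_v$ there is a locally constant function supported in $K_v$ whose trace on \eqref{loc} is $1$ for the type $\ft_v$ and $0$ for all other types. Indeed, on each Bernstein component the multiplicities of the $K_v$-types of Schneider and Zink form a finite unitriangular matrix \cite{SZ}, \cite[Theorem 3.7 and \S6]{Sho}. For the unramified type we take $1_{K_v}$.
\end{itemize}

\subsection{Intertwining operators} By \cite{MW}, the discrete spectrum of $\GL(n)$ consists of the representations $\mathrm{Speh}(\sigma,k)$ with $\sigma\in\Pi_{n/k}$, each with multiplicity one. The component at $v$ is obtained from \eqref{loc} on replacing $\delta_a$ by the local Speh representation $u(\delta_a,k)$.

We normalize the local intertwining operators by Rankin--Selberg factors. They are then products of the rank one operators on
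$$u(\delta_a,k)|\det|^s\times u(\delta_b,k').$$
On each $K_v$-type these are unitary for imaginary $s$, and rational in $s$ or in $q_v^s$ \cite[Theorem 2.1]{A6}. They and their inverses are holomorphic for $|\re s|<1$; see \cite[\S\S I.8--I.10]{MW} and \cite[\S4]{MS}.

The global normalizing factor of $\mathrm{Speh}(\sigma,k)\otimes\mathrm{Speh}(\sigma',k')$ is the quotient $L(s)/(\epsilon(s)L(1+s))$ of completed Rankin--Selberg factors. The product over the Speh exponents telescopes, and the functional equation gives
\begin{equation}\label{norm}
m(s)=Ce^{\kappa s}\prod_u\frac{L(u-s,\tilde\sigma\times\sigma')}{L(u+s,\sigma\times\tilde\sigma')},\qquad u=\tfrac{|k-k'|}2+1,\dots,\tfrac{k+k'}2 .
\end{equation}
Here $\kappa$ is a multiple of the logarithm of the conductor of the pair, so it depends only on $k$, $k'$ and the types. The function $L(s,\sigma\times\tilde\sigma')$ has order one and no zeros in $\re s\ge1$. It is entire, except for simple poles at $0$ and $1$ when $\sigma\cong\sigma'$ \cite{MW,Sh,GS}. In particular $m(0)=-1$ when the two Speh representations are equal. The integral of $|m'/m|$ over $[-iR,iR]$ grows at most polynomially \cite{Mu1}.

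\subsection{The trace formula} For $K$-finite $f\in C_c^\infty(G(\A)^1)$ we have
\begin{equation}\label{TF}
J_{\rm geom}(f)=\sum_{M,L,w}\frac{|W^M|}{|W^G|\,|\det(w-1)_{\fa_M^L}|}\sum_\pi\int_{i(\fa_L^G)^*}\tr\big(\mathcal M_L(\lambda,P)M_P(w,0)I_P(\pi,\lambda,f)\big)d\lambda .
\end{equation}
Here $M\subset L$ are Levi subgroups, $P=MN_P$ is a parabolic subgroup, $w$ is a permutation of the blocks of $M$ with fixed space $\fa_L$, and $\pi$ runs over the discrete spectrum of $M(\A)^1$. The operator $\mathcal M_L$ is attached to the $(G,M)$-family $M_{Q|P}(\lambda)^{-1}M_{Q|P}(\lambda+\Lambda)$. This is \cite[Theorem 8.2]{A1}, and it converges absolutely by \cite{MS}. The terms with $M=G$ and $\pi$ cuspidal add up to $\tr R_{\rm cusp}(f)$.

\section{Asymptotic expansions and estimates}

A family $u_T$, $T\ge2$, in a locally convex space has an \emph{expansion of order $(a,b)$} if
$$u_T\sim\sum_{j\ge0}\sum_{l=0}^bu_{jl}T^{a-j}(\log T)^l.$$
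Let $V$ be a Euclidean space. We call $g_T\in C_c^\infty(V)$ \emph{concentrated of order $(a,b)$} if the supports lie in a fixed compact set and $T^{-\dim V}g_T(\cdot/T)$ has an expansion of that order in the Schwartz space $\mathcal S(V)$.

By Taylor's formula, this property is preserved by multiplication by a smooth function and by diffeomorphisms fixing $0$, uniformly in compact parameters. It is also preserved by push-forward along linear surjections. The last operation restricts the transform
$$\hat g_T(\nu)=\int_Vg_T(X)e^{\nu(X)}dX$$
to a subspace. For $g\in C_c^\infty(\fa_\delta)$ put
$$N_\ft(g)=\sum_{\sigma\in\Pi_n(\ft)}\frac1{|W_\delta|}\sum_{w\in W_\delta}\hat g(w\nu_\sigma).$$
The following is the statement that we prove by induction.

\begin{thmC}
If $g_T$ is concentrated of order $(0,0)$ on $\fa_\delta$, then $N_\ft(g_T)$ has an expansion of order $(d_n,n-1)$.
\end{thmC}

For example, one may take $\hat g_T(\nu)=h(\nu/T)$ with $h$ any Paley--Wiener function.

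\begin{lemma}\label{prod}
(a) If $g_T$ is concentrated of order $(a,0)$, then $N_\ft(g_T)=O(T^{d_n+a})$.

(b) Suppose that Theorem C holds for $\GL(m_1),\dots,\GL(m_r)$. If $g_T$ is concentrated of order $(a,b)$ on $\prod\fa_{\delta_i}$, then $(\bigotimes N_{\ft_i})(g_T)$ has an expansion of order $\big(a+\sum d_{m_i},\,b+\sum(m_i-1)\big)$.
\end{lemma}

\begin{proof}
Since $\re\nu_\sigma$ is bounded, integration by parts gives $\hat g_T(\nu_\sigma)\ll T^a(1+\|\nu_\sigma\|/T)^{-d_n-1}$. Donnelly's bound now gives (a).

For (b), take smooth cutoffs $\chi_i$ whose product is $1$ near $0$ and on the supports. The tempered distributions $g\mapsto N_{\ft_i}(\chi_i\,T^{\dim\fa_{\delta_i}}g(T\cdot))$ have expansions in the weak topology. By the Banach--Steinhaus theorem the coefficients are tempered, and each normalized remainder is bounded by one Schwartz seminorm. We may therefore take the tensor product of these expansions and pair it with the expansion of $g_T$.
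\end{proof}

\begin{lemma}\label{mult}
Let $r$ be a distribution on $i\R^m$ that is a product, in independent groups of variables, of factors of the following kinds:
\begin{itemize}
\item a bounded rational function whose denominator is a product of terms $c+\ell(y)$, with $\ell$ a real linear form and $\re c\ne0$;
\item a digamma function $\psi(c+by)$, with $c>0$ and $b\in\R^\times$;
\item a Dirac mass at $0$.
\end{itemize}
Then $r(T\cdot)$ has an expansion in $\mathcal S'$ of order $(0,l)$, where $l$ is the number of digamma factors. Each of these factors is $\log T$ plus an expansion of order $(0,0)$.
\end{lemma}

\begin{proof}
It suffices to treat one factor. A Dirac mass is homogeneous.

By partial fractions, a factor of the first kind is a sum of polynomials times products $\prod(c_i+\ell_i)^{-k_i}$ in which the $\ell_i$ are linearly independent. After a change of sign we have $\re c>0$, and then
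$$(c+iTy)^{-k}=\frac{T^{-k}}{(k-1)!}\int_0^\infty x^{k-1}e^{-cx/T}e^{-ixy}dx .$$
Taylor's formula for $e^{-cx/T}$ gives an expansion in $\mathcal S'$ without logarithms. No positive power of $T$ survives in the sum, because the factor is bounded.

Finally, Gauss's formula gives
$$\psi(c+iTy)=\log T+\int_0^\infty\big(e^{-x}-\beta(x/T)e^{-ixy}\big)\frac{dx}x,\qquad\beta(t)=\frac{te^{-ct}}{1-e^{-t}} .$$
All derivatives of $\beta$ are bounded on $[0,\infty)$ and $\beta(0)=1$, so Taylor's formula applies again.
\end{proof}

\section{Test functions and an approximation lemma}

A \emph{symbol} is a finite sum $\Phi(k,Y)=\sum a_i(k)\Phi_i(Y)$ on $K_\infty\times\fp$ that is invariant under conjugation by $K_\infty$, where the $a_i$ are $K_\infty$-finite and $\Phi_i\in\mathcal S(\fp)$. We write $\hat\Phi$ for its transform in the second variable.

Fix a radial smooth function $\chi$ on $\fp$ that equals $1$ near $0$ and is supported in $\|X\|\le\eta$. The number $\eta>0$ will be small in terms of $n$ and $F$. Put
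$$f_{\Phi,T}(k\exp X)=\chi(X)\,T^d\,\Phi(k,TX).$$
This function is $K_\infty$-central and bi-$K_\infty$-finite.

\begin{lemma}\label{coef}
Let $LU$ be a parabolic subgroup of $G^1_\infty$, with split component $\exp\fa_L$. Let $\rho$ be an irreducible unitary representation of $L$ trivial on $\exp\fa_L$. In the compact picture, every $K_\infty$-finite matrix coefficient of $x\mapsto I(\rho,x,f_{\Phi,T})$ is the transform of a family on $\fa_L$ that is concentrated of order $(0,0)$ and supported in $\|X\|\le\eta$. For imaginary $\xi$,
\begin{equation}\label{lead}
\lim_{T\to\infty}\tr I(\rho,T\xi,f_{\Phi,T})=\int_{K_\infty\cap L}\hat\Phi(k,\xi)\,\tr\rho(k)\,dk ,
\end{equation}
where $\tr\rho$ is the distribution character of $\rho|_{K_\infty\cap L}$.
\end{lemma}

\begin{proof}
Write elements of $L$ as $\kappa e^Y$, with $\kappa$ compact and $Y\in\fp\cap\mathfrak l$. A matrix coefficient is the integral of $f_{\Phi,T}(k^{-1}\kappa e^Yuk')e^{x(Y)}$ against a smooth function of $(k,k',\kappa,Y,u)$.

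The $\fp$-coordinate $X$ of $e^Yu$ defines a diffeomorphism $(\fp\cap\mathfrak l)\times U\to\fp$ that preserves the origin. The $\fa_L$-component of $Y$ has norm at most $\|X\|$. The first assertion follows by pushing forward to $\fa_L$.

As $T\to\infty$, the unitary operator $I(\rho,T\xi,e^{Y/T})$ tends strongly to multiplication by $k\mapsto e^{\xi(\Ad(k)Y)}$. Our operators act on a fixed finite dimensional space, so we may pass to the limit in the trace. Frobenius's character formula and the invariance of $\Phi$ give \eqref{lead}.
\end{proof}

\begin{lemma}\label{approx}
Let $g_T$ be $W_\delta$-invariant and concentrated of order $(0,0)$ on $\fa_\delta$, and let $A\ge1$. There are symbols $\Phi_j$ such that $f_T=\sum_{j<A}T^{-j}f_{\Phi_j,T}$ satisfies
$$\tr I(\delta',\nu,f_T)=1_{\delta'=\delta}\,\hat g_T(\nu)+\hat e_{\delta',T}(\nu)$$
for all $\delta'$. Here $e_{\delta',T}$ is concentrated of order $(-A,0)$ and vanishes for all but finitely many $\delta'$.
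\end{lemma}

\begin{proof}
By Lemma \ref{coef} we can correct one power of $T$ at a time. It is therefore enough, given a $W_\delta$-invariant Schwartz function $H$, to find a symbol for which \eqref{lead} equals $H$ for $\rho=\delta$ and vanishes for the other types. By descending induction on the number of $\GL(2)$-blocks, we may disregard the finitely many contributing types that have more such blocks than $\delta$.

We identify $i\fp^*$ with $\fp$. For $X\in\fp$ let $E_{v,\xi}(X)$ be the spectral projections of $X_v$. Given places $v_i$, integers $b_i$ and a Schwartz function $h$, consider
\begin{equation}\label{basic}
(k,X)\mapsto\sum_{\xi_1,\dots,\xi_p}h(\xi_1,\dots,\xi_p,\|X\|^2)\prod_i\tr\big(k_{v_i}^{b_i}E_{v_i,\xi_i}(X)\big).
\end{equation}
Fourier inversion writes this as the integral of $\prod\tr(k_{v_i}^{b_i}e^{it_iX_{v_i}})$ against a Schwartz function of $(t,\|X\|^2)$. So it is the transform of a symbol. If $k$ and $X$ commute, let $\mu_v$ be the counting measure of the $n$ joint eigenvalues $(z,\xi)$ of $(k_v,X_v)$. Then \eqref{basic} equals $\int h\prod z_i^{b_i}\,d\mu_{v_1}\cdots d\mu_{v_p}$.

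Number the blocks of $\delta$ by $a=1,\dots,m$, with the $\GL(2)$-blocks first. Let $n_a$ be the size of the block $a$ and $v(a)$ its place. Put
$$\phi_a(z)=(z-z^{-1})(z^{\ell-1}-z^{1-\ell}),\qquad\tfrac12(z^e+z^{-e}),\qquad z^{-e},$$
according as $\delta_a$ is $D_\ell$, the character $\mathrm{sgn}^e$, or the character $z^e$ at a complex place. The $\mathrm O(2)$-character of $D_\ell$ vanishes on reflections, and on rotations it is the sum of the $z^j$ with $|j|\ge\ell$ and $j\equiv\ell\bmod2$. Hence $\phi_a$ pairs non-trivially with $\delta_a$, and trivially with every other block of the same size at that place.

Extend $H$ to a Schwartz function on $\R^m$. Put $h(\xi,t)=H(\xi)e^{-(t-\|\xi\|^2)^2}$, where $\|\xi\|$ is the norm of the block scalar matrix with entries $\xi_a$. Writing $x_a=(z_a,\xi_a)$ and $[x]$ for the unit mass at $x$, form
\begin{equation}\label{sieve}
\int h(\xi,\|X\|^2)\prod_{a=1}^m\phi_a(z_a)\,\Big(\mu_{v(a)}-\sum_{b<a,\ v(b)=v(a)}n_b[x_b]\Big)(dx_a).
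\end{equation}
When multiplied out, this is a linear combination of functions \eqref{basic}. We take that combination as $\hat\Phi$.

Let $\delta'$ have at most as many $\GL(2)$-blocks as $\delta$. Let $X\in\fa_{\delta'}$, and let $k$ lie in the support of the character of $\delta'$. At real places the integrand is invariant under $z\mapsto z^{-1}$. So we may regard $\mu_v$ as having one atom for each block of $\delta'$, with mass equal to the size of the block.

If $n_a=2$ then $\phi_a(\pm1)=0$, so $x_a$ must come from a $\GL(2)$-block of $\delta'$. The subtractions in \eqref{sieve} prevent any block from being used twice. Hence \eqref{sieve} vanishes unless $\delta'$ and $\delta$ have the same block sizes at every place. In that case it is a positive multiple of the sum of $H(\xi)\prod\phi_a(z_a)$ over all bijections between the blocks that preserve size and place. Inserting this in \eqref{lead}, we obtain $0$ if $\delta'\ne\delta$, and a non-zero multiple of $H$ if $\delta'=\delta$.
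\end{proof}

In the next two sections $f=f_{\Phi,T}\otimes f_{\rm fin}$, where $f_{\rm fin}=\bigotimes f_v$ is fixed and each $f_v$ is supported in $K_v$.

\section{Expansions for the conjugacy classes}

\subsection{Homogeneity} Let $H$ be a centralizer of a semisimple element in $G$, let $M$ be a Levi subgroup of $H$, and let $u\in M(F_\infty)$ be unipotent. Let $2e$ be the real dimension of the class induced from $u$ in $H(F_\infty)$. Through the exponential map, regard the weighted orbital integral $J_M(u,\cdot)$ as a distribution $\mathcal D$ supported on the nilpotent cone. Then
\begin{equation}\label{hom}
\mathcal D(\varphi(t\,\cdot))=t^{-e}\sum_{l\le\dim\fa_M^H}(-\log t)^l\,\mathcal D_l(\varphi),\qquad t>0,
\end{equation}
with tempered distributions $\mathcal D_l$; cf.\ \cite[\S10]{A4} and \cite{MM1,MM2}.

We recall the reason, since we shall need the top coefficient. By definition,
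$$J_M(u,\cdot)=\lim_{Z\to0}\sum_Lr_M^L(u,e^Z)J_L(e^Zu,\cdot),$$
with $Z$ in the Lie algebra of the split center of $M$. As $t\log u$ is conjugate to $\log u$ in $M$, the dilation multiplies $J_L$ by $t^{-e}$ and replaces $Z$ by $tZ$. In the limit, the family that defines $r_M^L$ satisfies $r_P(\Lambda,u,e^Z)=t^{-\Lambda(Y_P)}r_P(\Lambda,u,e^{tZ})$. Here the $Y_P$ are the vertices of a Minkowski sum of segments, one for each positive root of $M$.

The product formula for $(G,M)$-families and \cite[Corollary 6.3]{A4} now give \eqref{hom}. They also show that the last $\mathcal D_l$ is the volume of this polytope times the invariant integral over the induced class. Temperedness is a consequence of the scaling law.

\subsection{The geometric side} For $\gamma\in K_\infty$ let $c(\gamma)$ be the codimension of the space of $\Ad\gamma$-fixed vectors in $\fp$. We use the same notation for conjugates of $\gamma$.

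\begin{lemma}\label{geom}
The geometric side $J_{\rm geom}(f)$ is a finite sum of terms indexed by an element $\gamma\in G(F)$ of finite order, a Levi subgroup $M$ of its centralizer $H$, and a unipotent class $u$ of $M$. Such a term has an expansion of order $(d-c(\gamma)-e,\dim\fa_M^H)$.
\end{lemma}

\begin{proof}
A class that meets the support of $f$ has an integral characteristic polynomial with bounded coefficients. If $\eta$ is small, all its roots have modulus one, so the semisimple part $\gamma$ has finite order.

Arthur's descent formula \cite[Lemma 6.2]{A3} expresses the contribution of $\gamma$ as an integral, over a compact set of $y\in H(\A)\backslash G(\A)$, of unipotent distributions on Levi subgroups of $H$. The weight in $y$ is a polynomial in Iwasawa coordinates, and so it is smooth. We insert the fine expansion \cite{A2} and separate the finite places by the splitting formula \cite{A5}. This gives a finite linear combination, with coefficients independent of $T$, of numbers $\mathcal D(\Psi_T)$, where
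$$\Psi_T(Z)=\int_{G^1_\infty}f_{\Phi,T}(y^{-1}\gamma e^Zy)\,b(y)\,dy,\qquad b\in C_c^\infty(G_\infty^1).$$
Here $\mathcal D$ is a weighted orbital integral on a Levi subgroup of $H$, composed with integration over a unipotent radical. It still satisfies \eqref{hom}.

After conjugating at infinity we may assume that $\gamma\in K_\infty$. By Mostow's decomposition we can write $y=ge^Yk$, with $g$ in the centralizer of $\gamma$ and $Y\in\fp$ orthogonal to the fixed vectors. The variable $Y$ has dimension $c(\gamma)$, and $k$ drops out.

Put $Z'=\Ad(g^{-1})Z$, and let $X$ be the $\fp$-coordinate of $e^{-Y}\gamma e^{Z'}e^Y$. For nilpotent $Z$ we have $X=0$ only if $Y=Z=0$. To first order,
$$X=(1-\Ad\gamma^{-1})Y+Z'_\fp .$$
The two summands are orthogonal, and $\|Z'_\fp\|^2=\frac12\|Z'\|^2$ for nilpotent $Z'$. Hence $\|X\|\gg\|Y\|+\|Z\|$ on the relevant compact set when $Z$ is nilpotent.

Choose a smooth function $\omega$ with bounded derivatives that equals $1$ near the nilpotent cone and is supported within distance $1$ of it. Multiplying $\Psi_T$ by $\omega(TZ)$ and by a large fixed cutoff does not change $\mathcal D(\Psi_T)$. Now replace $(Y,Z)$ by $(Y/T,Z/T)$. Then $TX$ is smooth in $(Y,Z,1/T)$ with derivatives of polynomial growth, and on the support
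$$1+\|TX\|\gg\|Y\|+\|Z\|.$$
By Taylor's formula, the modified function $\Psi_T(\cdot/T)$ has an expansion of order $(d-c(\gamma),0)$ in the Schwartz space. It remains to apply \eqref{hom} with $t=T$.
\end{proof}

\section{The non-cuspidal terms}

Fix $M=\prod_{i=1}^r\GL(n_i)$, $L$ and $w$ in \eqref{TF}. Write $\pi=\bigotimes\pi_i$ with $\pi_i=\mathrm{Speh}(\sigma_i,k_i)$ and $\sigma_i\in\Pi_{m_i}(\ft_i)$. Only finitely many choices of the $k_i$ and $\ft_i$ contribute, and we fix one of them.

At each place $\pi_v$ is induced from a twist of a \emph{fixed} product of local Speh representations on a Levi subgroup $M_v\subset M$. We call the twisting parameter $\nu_v$. We treat the Archimedean places together and write $\nu=(\nu_{\sigma_i})_i$ for $\nu_\infty$. Note that $\nu$ vanishes on $\fa_M$.

\begin{lemma}\label{spec}
The integral in \eqref{TF}, as a function of $(\sigma_i)$, is a finite sum of functions
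$$1_{\mathcal E}(\sigma_1,\dots,\sigma_r)\,\hat g_T(\nu).$$
Here $\mathcal E$ is a set of conditions of the form $\sigma_i\cong\sigma_j$, and $g_T$ is concentrated of order $(\dim\fa_L^G,\dim\fa_L^G)$. Neither depends on the $\sigma_i$.
\end{lemma}

\begin{proof}
\emph{Step 1: the operator $M_P(w,0)$.} The trace vanishes unless $w\pi\cong\pi$, which is a set of conditions of the stated form. Since $I_P(\pi,0)$ is irreducible, the stabilizer of $\pi$ acts on it by scalars.

A transposition acts by $m(0)=-1$ times a product of local scalars, which are $1$ at the unramified places. Each local scalar is a root of unity of bounded order. It is also holomorphic in the connected region $|\re\nu_a|<\frac12$, so it is constant. Thus $M_P(w,0)$ is a scalar that depends only on the fixed data.

\emph{Step 2: splitting and descent.} Let $S$ be a finite set of places outside which all data are unramified. The family defining $\mathcal M_L$ is the product of a scalar family, formed from the factors \eqref{norm}, and of the normalized local families at $v\in S$. The family at $v$ is the restriction of a $(G,M_v)$-family in the variable $x=\nu_v+\lambda$.

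Apply the splitting formula to the product, and then the descent formula from $L$ to $M_v$ at each place \cite[\S7]{A5}. Evaluate the scalar factor by \cite[Corollary 7.3]{A1}. The integrand becomes a fixed linear combination of products
\begin{equation}\label{split}
\prod_{\alpha\in E}\frac{m_\alpha'}{m_\alpha}(\lambda(\alpha^\vee))\ \prod_{v\in S}\tr\Big(r_v\big(p_v(\nu_v+\lambda)\big)\,I_v(\nu_v+\lambda,f_v)\Big).
\end{equation}
Here $E$ is a set of roots of $M$, and $r_v$ is Arthur's weight operator $\mathcal R_{M_v}^{Q_v}$ for a parabolic subgroup $Q_v$ with Levi component $L_v$. The map $p_v$ is the projection to $(\fa_{M_v}^{L_v})^*$.

To see that $r_v$ depends only on $p_v(x)$, note that the trace does not depend on the base parabolic subgroup of the local family. We take that subgroup inside $Q_v$. Then $r_v$ is a polynomial in the rank one operators for the roots of $L_v$, their inverses and their derivatives. By \S2.3 it is rational, bounded on the imaginary space, and holomorphic in the convex tube where all $|\re(x_a-x_b)|<1$. This tube contains $0$ and $p_v(\nu_v)$.

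The coefficient of \eqref{split} vanishes unless
$$y_\alpha=\lambda(\alpha^\vee)\quad(\alpha\in E),\qquad y_v=p_v(\lambda)\quad(v\in S)$$
form a system of linear coordinates on $(\fa_L^G)^*$. The only factor that involves more than one group of coordinates is $I_\infty(\nu+\lambda,f_{\Phi,T})$. By Lemma \ref{coef} its entries are Paley--Wiener functions of exponential type $O(\eta)$. We choose $\eta$ so that this type is less than $\log2$ in each of the finitely many coordinate systems.

\emph{Step 3: the finite places.} For finite $v$ the operator $I_v(x,f_v)$ does not depend on $x$, since $f_v$ is supported in $K_v$. The function $r_v$ has a Fourier series with frequencies in $\log q_v$ times the coroot lattice. Integration in $y_v$ therefore kills all terms except the constant one. By holomorphy in the tube, the constant term does not depend on $\nu_v$. So the factor at $v$ may be replaced by a constant.

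\emph{Step 4: the $L$-functions.} Let $\alpha=e_i-e_j$ and $s=y_\alpha$. By \eqref{norm},
$$\frac{m'_\alpha}{m_\alpha}(s)=\kappa-\sum_u\Big(\frac{L'}L(u+s,\sigma_i\times\tilde\sigma_j)+\frac{L'}L(u-s,\tilde\sigma_i\times\sigma_j)\Big).$$
Indent the contour to the right of $0$. As in the explicit formula, move it far to the right for the first terms and far to the left for the second ones. We cross no zeros. We cross a pole only if $\pi_i\cong\pi_j$; it lies at $s=0$ and has residue $-1$.

On the new contours the finite parts are absolutely convergent Dirichlet series with frequencies at least $\log2$. They therefore integrate to zero. The Archimedean $L$-factors are products of functions
$$\Gamma_{F_v}\big(u+c\pm(x_a-x_b)\big),\qquad c\ge0,\quad x=\nu+\lambda .$$
As $u\ge1$ and $|\re(\nu_a-\nu_b)|<1$, their contours can be moved back to the axis.

Thus $m'_\alpha/m_\alpha$ may be replaced by a fixed linear combination of a constant, of digamma functions of the differences $x_a-x_b$, and of $1_{\pi_i\cong\pi_j}$ times the Dirac mass at $y_\alpha=0$.

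\emph{Step 5: removing $\nu$ from the weight.} Apart from the factors $1_{\mathcal E}$, we are left with finitely many integrals
$$\int_{i(\fa_L^G)^*}r\big(q(\nu+\lambda)\big)\,\hat h_T(\nu+\lambda)\,d\lambda .$$
Here $\hat h_T$ is a matrix coefficient as in Lemma \ref{coef}, and $r$ is as in Lemma \ref{mult}. The map $q$ is real linear, and it is bijective on $(\fa_L^G)^*$. Its components are $p_\infty$, the differences $x_a-x_b$ that occur in the digamma factors, and the remaining coordinates. We extend the remaining coordinates through restriction to $\fa_M$, so that they vanish on $\nu$.

Write $\nu=\nu'+\lambda(\nu)$, with $q(\nu')=0$ and $\lambda(\nu)\in(\fa_L^G)^*_{\mathbb C}$. The rational and digamma factors are holomorphic and of polynomial growth over the segment from $0$ to $\re q(\nu)$. The variables of the Dirac masses are not moved by $\lambda(\nu)$. So Cauchy's theorem turns the integral into
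\begin{equation}\label{final}
\int_{i(\fa_L^G)^*}r(q(\lambda))\,\hat h_T(\nu'+\lambda)\,d\lambda .
\end{equation}
The linear map $(\nu,\lambda)\mapsto\nu'+\lambda$ is injective. Hence $\hat h_T(\nu'+\lambda)$ is the transform of a concentrated family of order $(0,0)$. Replace $\lambda$ by $T\lambda$ and apply Lemma \ref{mult}. This shows that \eqref{final} equals $\hat g_T(\nu)$, with $g_T$ concentrated of order $(\dim\fa_L^G,l)$, where $l\le\dim\fa_L^G$ is the number of digamma factors.
\end{proof}

Suppose that Theorem C is known for the $\GL(m_i)$. The conditions $\mathcal E$ restrict $\hat g_T$ to a diagonal subspace, and Lemma \ref{spec} holds for every choice of representatives $\nu_{\sigma_i}$. By Lemma \ref{prod}(b), the sum of each term over $\pi$ has an expansion of order
\begin{equation}\label{order}
\Big(\dim\fa_L^G+{\sum_i}'d_{m_i},\ \ \dim\fa_L^G+{\sum_i}'(m_i-1)\Big).
\end{equation}
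The sums take one index from each class defined by $\mathcal E$. The first entry is at most $d-\dim_\R N_P(F_\infty)$, and the second is at most $n-1$.

\section{Main Theorems}

\subsection{Proof of Theorem C} We use induction on $n$, and we may assume that $g_T$ is $W_\delta$-invariant. Choose $f_{\rm fin}$ as in \S2.2 so that it selects the types $\ft_v$, and choose $f_T$ by Lemma \ref{approx}. By Lemma \ref{prod}(a),
$$N_\ft(g_T)=\tr R_{\rm cusp}(f_T\otimes f_{\rm fin})+O(T^{d-A}).$$
The trace equals $J_{\rm geom}$ minus the non-cuspidal terms of \eqref{TF}. The geometric side has an expansion of order $(d,n-1)$ by Lemma \ref{geom}. For $n=1$ there are no other terms. For $n>1$ the other terms have all $m_i<n$, so \eqref{order} applies to them. Since $A$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem A} First let $G=\GL(n)$. The multiplicity with which $\sigma$ contributes to $\Theta$ depends only on its type, and only finitely many types contribute. The eigenvalue is $c_\delta-\langle\nu_\sigma,\nu_\sigma\rangle$, where $c_\delta$ depends only on $\delta$.

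The function $e^{\langle\nu,\nu\rangle/T^2}$ is the transform of a Gaussian of width $1/T$. Cutting this Gaussian off outside a fixed ball changes the sum by $O(T^{-A})$ for every $A$. So Theorem C gives the expansion.

Now let $G$ be an inner form. We use the Jacquet--Langlands correspondence \cite{Ba,BR}. For cuspidal $\sigma$ let $k_\sigma$ be the least $k$ such that every local component of $\mathrm{Speh}(\sigma,k)$ has a non-zero transfer. The cuspidal representations of $G$ have multiplicity one, and they correspond bijectively to the representations $\mathrm{Speh}(\sigma,k_\sigma)$ of $\GL(n,\A)$.

The local transfer commutes with parabolic induction and with twists, and it preserves infinitesimal characters. So $k_\sigma$, and the restriction of the transfer to a maximal compact subgroup, depend only on the type of $\sigma$. The eigenvalue is a constant minus $k_\sigma\langle\nu_\sigma,\nu_\sigma\rangle$. Only finitely many types contribute, because $K_f$ bounds the inertial cuspidal supports and $\tau$ bounds the real part of the infinitesimal character. Theorem C for the divisors of $n$ now applies.

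The statement about $\zeta_{\rm cusp}$ follows by taking the Mellin transform in $t=T^{-2}$. \qed

\subsection{Proof of Theorem B} Take $f_{\rm fin}=1_{K(N)}/\vol K(N)$. By \eqref{lead} and Lemma \ref{approx}, we can represent $\Theta$ to any order by a test function $f$ whose leading symbol satisfies
$$\hat\Phi_0(k,\xi)=\tr\tau(k)\,e^{-\|\xi\|^2}.$$
The other symbols carry a factor $T^{-1}$, so they do not affect the first occurrence of a given power of $\log T$. For $N\ge3$ only $\gamma=1$ occurs in Lemma \ref{geom}, since a root of unity congruent to $1$ modulo $N$ equals $1$.

\emph{Normalizations.} Give $\fa_M^G$ the measure for which the lattice spanned by the $e_i-e_j$ has covolume one, and let $d\lambda$ be the dual measure. Let $f_P$ be the constant term of $f$, and put
$$V_M=\vol(M(\Q)\backslash M(\A)^1)f_P(1),\qquad S_M=\sum_{\pi\ \rm cuspidal}\int\tr I_P(\pi,\lambda,f)\,d\lambda .$$
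The constant term of a Gaussian symbol is Gaussian, and $\vol(\GL(m,\Q)\backslash\GL(m,\A)^1)=\frac12\vol(\GL(m,\Z)\backslash X_m)$. Hence
\begin{equation}\label{V}
V_M\sim\dim\tau\,\frac{|\GL(n,\Z/N)|}{N^{\dim N_P}}\prod_i\frac{v_{n_i}}2T^{d_{n_i}}\int e^{-\|\lambda\|^2/T^2}d\lambda .
\end{equation}
The integral equals $T\sqrt{n/(4\pi(n-1))}$ for $M_1=\GL(n-1)\times\GL(1)$. It equals $\sqrt n\,(T/\sqrt{4\pi})^{n-1}$ for $M_0$. By Frobenius reciprocity, and up to terms that carry an extra factor $T^{-1}$,
\begin{equation}\label{S}
S_M=\frac{|\GL(n,\Z/N)|}{N^{\dim N_P}|M(\Z/N)|}\sum_{\otimes\tau_i\subset\tau}\ \prod_i\Theta_{n_i,\tau_i}(T)\int e^{-\|\lambda\|^2/T^2}d\lambda .
\end{equation}
The sum runs over the constituents of $\tau|_{K_\infty\cap M}$. The leading term of each $\Theta_{n_i,\tau_i}$ comes from the central elements, by Lemma \ref{geom} and \eqref{order}. Therefore $S_{M_1}\sim V_{M_1}$ for $N\ge3$, and $S_{M_1}\sim4V_{M_1}$ for $N=1$ and trivial $\tau$.

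\emph{The leading logarithms.} Let $M$ have $r$ blocks. We omit the factor $|W^M|/|W^G|$, which is common to both sides of \eqref{TF}.

On the spectral side take $L=M$ and $\pi$ cuspidal. The scalar family gives the sum, over the spanning trees on the blocks, of $\prod(-m'_\alpha/m_\alpha)$. By Step 4 and Lemma \ref{mult}, the logarithmic part of the factor for the edge $ij$ is $n_in_j\log T$. By the weighted form of Cayley's formula, the part in which every edge gives its logarithm is
\begin{equation}\label{sp}
n^{r-2}n_1\cdots n_r\,(\log T)^{r-1}S_M .
\end{equation}

On the geometric side take $\gamma=u=1$. The global coefficient is $\vol(M(\Q)\backslash M(\A)^1)$ \cite{A2}. For two blocks of sizes $(m,1)$, Arthur's weight at the unipotent matrix with last column $(x,1)$ is $\log\|(x,1)\|$. So the corresponding segment in \S5.1 is $[0,e_i-e_j]$. The polytope has volume $z_{M_1}=1$ for $M_1$. For $M_0$ its volume is the number of spanning trees, $z_{M_0}=n^{n-2}$. For these two groups the leading logarithmic part is thus
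\begin{equation}\label{ge}
z_M(-\log T)^{r-1}V_M .
\end{equation}

\emph{Proof of (i).} If $\gamma\in\mathrm O(n)$ is not scalar, then $c(\gamma)\ge n-1$. Indeed, either $\R^n$ splits into two invariant subspaces with no common eigenvalue, or the symmetric matrices commuting with $\gamma$ are the Hermitian matrices for a complex structure. A logarithm in Lemma \ref{geom} requires $e\ge1$, so such $\gamma$ give no logarithm of order $T^{d-n+1}$ or higher.

For $\gamma=\pm1$ and $M\neq G$ we have $e\ge\dim N_P\ge n-1$. Equality holds only if $u=1$ and $M$ is conjugate to $M_1$. By \eqref{order}, the only non-cuspidal terms of order $T^{d-n+1}$ have $L=M$ conjugate to $M_1$ and $\pi$ cuspidal. All others are smaller, and by Lemma \ref{prod}(a) the sum over $\pi$ adds no logarithm at the leading order.

There are $n$ conjugates of $M_1$, each with weight $1/n$. We subtract \eqref{sp} from \eqref{ge}. For $N\ge3$ this gives
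$$-\big(1+(n-1)\big)V_{M_1}\log T.$$
For $N=1$ and trivial $\tau$, both $\gamma=\pm1$ contribute, and we get
$$-\big(2+4(n-1)\big)V_{M_1}\log T.$$
Now (i) follows from \eqref{V}.

\emph{Proof of (ii).} By Lemma \ref{geom}, the power $(\log T)^{n-1}$ occurs on the geometric side only for central $\gamma$ and $M=M_0$, and there $d-e=n-1$. By \eqref{order}, it occurs among the non-cuspidal terms only through \eqref{sp}, with each $\GL(n_i)$ contributing $(\log T)^{n_i-1}$. Induction therefore shows that its coefficient in Theorem C is always $O(T^{n-1})$.

We claim that its coefficient in $\Theta$ is asymptotic to $\beta_nV_{M_0}/n!$, where $\beta_n$ depends only on $n$. This holds for $n=1$ with $\beta_1=1$. In general it follows by induction from \eqref{V}--\eqref{ge}, which give
$$(-1)^{n-1}n^{n-2}=\sum n^{r-2}\prod_{i=1}^rn_i\beta_{n_i}.$$
The sum runs over the partitions of $\{1,\dots,n\}$ into sets, of sizes $n_1,\dots,n_r$.

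If we substitute $\beta_m=x^{m-1}m^{m-2}$, the right side counts the spanning trees on $n$ vertices together with a subset of their edges, each chosen edge having weight $x$. It then equals $(1+x)^{n-1}n^{n-2}$. The recursion has a unique solution, so
$$\beta_n=(-2)^{n-1}n^{n-2}.$$
Together with \eqref{V} for $M_0$, this proves (ii). \qed

\end{document}
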